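\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\Z}{\mathbb Z}\nc{\Q}{\mathbb Q}\nc{\R}{\mathbb R}\nc{\C}{\mathbb C}
\nc{\I}{\mathbb I}\nc{\A}{\mathcal A}
\nc{\U}{\mathbf U}\nc{\Ui}{{\mathbf U^\imath}}\nc{\Uidot}{{\dot{\mathbf U}^\imath}}
\nc{\g}{\mathfrak g}\nc{\kk}{\mathfrak k}\nc{\h}{\mathfrak h}\nc{\m}{\mathfrak m}
\nc{\fa}{\mathfrak a}\nc{\ft}{\mathfrak t}\nc{\fl}{\mathfrak l}
\nc{\cH}{\mathcal H}\nc{\cB}{\mathcal B}\nc{\cR}{\mathcal R}\nc{\cK}{\mathcal K}
\nc{\la}{\lambda}\nc{\al}{\alpha}\nc{\ep}{\epsilon}\nc{\vs}{\varsigma}
\nc{\ipsi}{\psi_\imath}\nc{\tK}{\widetilde K}\nc{\ii}{\mathrm i}
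\nc{\cc}{\mathsf c}\nc{\dd}{\mathsf d}\nc{\hU}{\widehat U}
\nc{\gr}{\operatorname{gr}}\nc{\Hom}{\operatorname{Hom}}\nc{\End}{\operatorname{End}}
\nc{\dlog}{\,d\log}

\begin{document}

\title[Cell filtrations for quantum symmetric pairs]{Cell filtrations and Weyl modules for\\ quantum symmetric pairs of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\U,\Ui)$ be a quantum symmetric pair attached to an arbitrary Satake diagram of finite type. We show that the $\imath$canonical basis of a tensor product of simple $\U$-modules is adapted to a filtration by sums of $\Ui$-isotypic components, and that the homomorphisms between the layers are spanned by integer matrices. This gives Weyl modules for $\Ui$, Weyl filtrations of the restrictions of Weyl modules at every nonzero complex $q$, and a refined Peter--Weyl theorem for $\Uidot$, all of whose cells are finite. The proof turns $\imath$canonical basis elements into solutions of differential equations depending on $\log q$, and applies Carlson's theorem.
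\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\U$ be a quantum group of finite type. The canonical basis of a based $\U$-module records how that module decomposes: suitable sums of isotypic components are spanned by basis elements \cite[Chapter 27]{Lu94}. Lusztig deduced from this a refined Peter--Weyl theorem and a theory of cells for the modified quantum group \cite[Chapter 29]{Lu94}.

A quantum symmetric pair $(\U,\Ui)$ deforms a symmetric pair $(\g,\kk)$; see \cite{Le03,Ko14}. Bao and Wang \cite{BW18a,BW18b,BW21} constructed $\imath$canonical bases on based $\U$-modules and on the modified algebra $\Uidot$. Their theory has no counterpart of the two chapters just mentioned. That is, it does not say how $\imath$canonical bases reflect the branching from $\g$ to $\kk$.

Some cases have been understood. Watanabe constructed based structures on simple $\Ui$-modules in quasi-split type AIII with an asymptotic parameter \cite{Wa21} and in type AI \cite{Wa23}. For suitable parameters, the trivial isotypic quotient is treated in all finite types by his stability theorem \cite{Wa24a} and by Bao and Song \cite{BS}.

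\subsection{Obstacles}
Lusztig's proof is an induction on highest weights. The algebra $\Ui$ has no triangular decomposition in general, and its $\imath$weights see only part of a Cartan subalgebra of $\kk$.

The literal analogue of his statement is also false. In split rank one, the generator of $\Ui$ acts on $L(1)$ with eigenvalues $\pm1$, and neither eigenline contains an $\imath$canonical basis element. Isotypic components therefore have to be grouped as well as ordered.

Finally, there is no positivity to appeal to. The $\imath$canonical bases include Kazhdan--Lusztig bases of type B with unequal parameters \cite{BWW18} and their quasi-parabolic versions \cite{SW23}, where negative coefficients occur.

\subsection{Goal}
We shall develop the missing theory for every Satake diagram of finite type. We allow all parameters of \cite[Definition 3.1]{BW21} with
\begin{equation}\label{eq:par}
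\kappa_i=0,\qquad \vs_i=\pm q^{m_i}\quad(m_i\in\Z).
\end{equation}

The grouping and the order both come from a shifted Casimir element $\cc=C_\kk+2\chi$. Here $\chi$ is a central element of $\kk$ determined by the parameters, and it is zero outside the Hermitian types. A finite-dimensional $\U$-module is a direct sum of $\Ui$-submodules $M[\ell]$, where $M[\ell]$ specializes at $q=1$ to the $\ell$-eigenspace of $\cc$ (Proposition~\ref{prop:level}). We call $\ell$ the \emph{level}, and put
\[
M[\ge\ell]=\bigoplus_{\ell'\ge\ell}M[\ell'],\qquad \gr_\ell M=M[\ge\ell]/M[>\ell].
\]
A based $\U$-module is of \emph{tensor type} if it is a based subquotient of some $L(\la_1)\otimes\cdots\otimes L(\la_n)$. All simple $\Uidot$-modules below are summands of finite-dimensional $\U$-modules.

\begin{mainthm}\label{A}
If $M$ is of tensor type, then every $M[\ge\ell]$ is spanned by a subset of the $\imath$canonical basis.
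\end{mainthm}

Thus each layer $\gr_\ell M$ is a based $\Ui$-module. These layers are rigid.

\begin{mainthm}\label{B}
Let $M$ and $M'$ be of tensor type.
\begin{enumerate}
\item The space $\Hom_{\Uidot}(\gr_\ell M,\gr_\ell M')$ is spanned by maps whose matrices in the $\imath$canonical bases have entries in $\Z$.
\item Every based submodule of $\gr_\ell M$ has a based complement.
\item Each simple $\Uidot$-module $X$ has a $\Q[q,q^{-1}]$-form $\Delta^\imath(X)$, independent of $M$, such that the $\Q[q,q^{-1}]$-form of $\gr_\ell M$ is a direct sum of modules $\Delta^\imath(X)$.
\end{enumerate}
\end{mainthm}

We call $\Delta^\imath(X)$ the \emph{Weyl module} of $X$. By base change, the restriction of a Weyl module of $\U$ has a filtration by Weyl modules of $\Uidot$ at every $q\in\C^\times$, including roots of unity of any order.

Let $\Uidot[\ge\ell]$ be the ideal of elements which annihilate all simple modules of level less than $\ell$, and define $\Uidot[>\ell]$ likewise. The cell preorders are defined in the usual way from the structure constants of the $\imath$canonical basis.

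\begin{mainthm}[Refined Peter--Weyl theorem]\label{C}\leavevmode
\begin{enumerate}
\item Each ideal $\Uidot[\ge\ell]$ is spanned by a subset of the $\imath$canonical basis of $\Uidot$.
\item The quotient $\Uidot[\ge\ell]/\Uidot[>\ell]$ is isomorphic to $\prod_X\End_{D_X}(X)$, where $X$ runs over the finitely many simple modules of level $\ell$ and $D_X=\End_{\Uidot}(X)$. In particular, all two-sided cells are finite.
\item Two basis elements of the same level which are comparable in the left preorder lie in the same left cell.
\end{enumerate}
\end{mainthm}

A level may contain several two-sided cells, and we do not classify them. Nor do we treat nonzero parameters $\kappa_i$.

\subsection{Differential equations}
Put $q=e^{\pi\ii h}$. We realize $\U$ and $\Ui$ on the solutions of equations of Knizhnik--Zamolodchikov type with an irregular singularity. Levels then become exponents at a regular singular point. Up to a common factor, the Pl\"ucker coordinates of a level subspace turn out to be holomorphic of exponential type for $\operatorname{Re}h\ge0$, and bounded on the imaginary axis. Their ratios are rational functions of $q$. Carlson's theorem forces these ratios to be constant, and the integrality of the $K$-matrix completes the proof of Theorem~\ref{A}.

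The realization of $\U$ is due to Toledano Laredo \cite{TL16}; see also \cite{TLX23}. We include a proof because we need exact normalizations. The relation between cyclotomic KZ equations and quantum symmetric pairs is developed in \cite{En07,DNTY23}, and Xu \cite{Xu23} obtained solutions of reflection equations from Stokes matrices. What is new here is the identification of the Stokes coideal for an arbitrary Satake diagram, and the use of growth in $h$ to control canonical bases.

\subsection{Black nodes}
When $\I_\bullet\neq\emptyset$, the irregular term is not a regular element of $\g$. The equations then control only the multiplicity spaces of the subalgebra $\U_{\I_\bullet}$. We recover the whole of $M$ as such a multiplicity space inside $M\otimes V$, for a large module $V$. The equations for $\U$ and for $\Ui$ are compared by translating all the points to infinity together. In this direction no resonance occurs, so the comparison has no poles in $h$.

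\subsection{The organization}
Section~\ref{sec:QSP} fixes notation and contains the reduction to multiplicity spaces. Section~\ref{sec:ODE} introduces the equations and the estimates. Sections~\ref{sec:U} and~\ref{sec:Ui} realize $\U$ and $\Ui$ on their solutions. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{sec:main}, and Theorem~\ref{C} in Section~\ref{sec:PW}.

\section{Quantum symmetric pairs and based modules}\label{sec:QSP}

\subsection{}
We follow the notation of \cite{Lu94,BW21}, with a simply connected root datum of finite type and $\A=\Z[q,q^{-1}]$. The coproduct is
\[
\Delta(E_i)=E_i\otimes1+\tK_i\otimes E_i,\qquad \Delta(F_i)=1\otimes F_i+F_i\otimes\tK_i^{-1}.
\]
Fix an admissible pair $(\I_\bullet,\tau)$ and put $\theta=-w_\bullet\tau$. Let $\U_\m$ be generated by $\U_{\I_\bullet}$ and the $K_\mu$ with $\theta\mu=\mu$. Then $\Ui$ is generated by $\U_\m$ and
\[
B_i=F_i+\vs_iY_i,\qquad Y_i=T_{w_\bullet}(E_{\tau i})\tK_i^{-1}\qquad(i\in\I_\circ).
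\]
We assume \eqref{eq:par}, and use the following known facts.

\begin{enumerate}
\item[(F1)] Both $\Delta(F_i)-F_i\otimes\tK_i^{-1}$ and $\Delta(Y_i)-Y_i\otimes\tK_i^{-1}$ lie in $\U_\m\otimes\U$ \cite[Proposition 5.2 and its proof]{Ko14}.
\item[(F2)] The anti-involution $\wp$, with $\wp(E_i)=q_i^{-1}F_i\tK_i$, preserves $\Ui$ \cite[Proposition 3.11]{BW21}. It is the adjunction for the contravariant form on a tensor product of simple modules. Hence finite-dimensional $\U$-modules are semisimple over $\Ui$ and over $\Uidot$.
\item[(F3)] The $\imath$canonical basis element $b^\imath$ is the unique element fixed by $\ipsi=\Upsilon\psi$ and congruent to the canonical basis element $b$ modulo $q^{-1}$. The weights $\mu$ occurring in $\Upsilon$ satisfy $\mu\ge0$ and $\theta\mu=-\mu$. On $M\otimes V$ we have $\ipsi=\Theta^\imath(\ipsi\otimes\psi)$, where the terms of $\Theta^\imath-1$ lie in $\Ui\otimes\U^+_\mu$ with $\mu\neq0$ \cite[Theorem 3.8 and \S6]{BW21}.
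\item[(F4)] The extremal vector $\eta^\bullet_\la$ of weight $w_\bullet\la$ generates $L(\la)$ over $\Ui$. There is a $\Ui$-isomorphism $\mathcal T:L(\la)\to{}^\omega L(\la^\tau)$ which sends it to the lowest weight vector and identifies the $\A$-forms; see \cite{BW18b} and \cite[Theorem 3.15]{BW21}.
\end{enumerate}

\subsection{The classical pair}
Let $\g\supset\h$ be the semisimple Lie algebra and $G$ the simply connected group. We identify $\h$ with $\h^*$ by the invariant form with $(\al_i,\al_j)=i\cdot j$. All $\g$-modules are finite-dimensional. They carry the real structure of the split form and a contravariant inner product.

At $q=1$ the generators of $\Ui$ generate the fixed subalgebra $\kk$ of an involution $\theta$ of $\g$ \cite[\S10]{Ko14}. The subalgebra $\kk$ is real, and is stable under transposition by (F2). Let $\g_\bullet$ be the semisimple subalgebra attached to $\I_\bullet$, and put
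\[
\ft=\h^\theta,\qquad\fa=\h^{-\theta},\qquad\m=\g_\bullet+\ft.
\]

\begin{lem}\label{lem:chi}
There is a real symmetric central element $\chi\in\kk$ with $4(\al_i,\chi)=m_{\tau i}-m_i$ for all $i\in\I_\circ$. It can be chosen to vanish on each irreducible factor having a node with $\theta\al_i=-\al_i$.
\end{lem}

\begin{proof}
We may assume that the pair is irreducible. We have $m_i=m_{\tau i}$ unless $\tau i\ne i$ and $(\al_i,\theta\al_i)\ne0$. If there is no such pair $\{i,\tau i\}$, take $\chi=0$. Otherwise the list of Satake diagrams shows that this pair is unique, that the type is AIII/AIV without a $\tau$-fixed white node, DIII of odd rank, or EIII, and that no node has $\theta\al_j=-\al_j$. In these types the center of $\kk$ is a line $\C\chi_0$, with $\chi_0$ real.

The nonzero character $(\chi_0,\cdot)$ of $\kk$ vanishes on $\g_\bullet$. It vanishes on the specialization $b_j$ of $B_j$, which has nonzero $\ft$-weight. For each remaining pair $j\ne\tau j$ it vanishes on $\al_j-\al_{\tau j}\in\C[b_j,b_{\tau j}]$. It is therefore nonzero on $\al_i-\al_{\tau i}$. Transposition fixes $\h$ and preserves $\C\chi_0$, so $\chi_0$ is symmetric. Since $2(\al_j,\chi_0)=(\al_j+\theta\al_j,\chi_0)=(\al_j-\al_{\tau j},\chi_0)$, a real multiple of $\chi_0$ will do.
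\end{proof}

For a nondegenerate subalgebra $\mathfrak s$, let $C_{\mathfrak s}$ and $\Omega_{\mathfrak s}$ be its Casimir element and Casimir tensor. We omit the subscript when $\mathfrak s=\g$. Write $C=C_\h+\sum_{\al>0}C_\al$, where $C_\al=e_\al f_\al+f_\al e_\al$ and $(e_\al,f_\al)=1$. Set
\[
\cc=C_\kk+2\chi,\qquad \dd=\cc-\tfrac12C,\qquad\Omega_\theta=(1\otimes\theta)\Omega=2\Omega_\kk-\Omega .
\]
The coproduct of $\dd$ is $\dd\otimes1+1\otimes\dd+\Omega_\theta$. The component of $\dd$ of $\fa$-weight zero is
\[
\dd_0=\tfrac12(C_\m-C_\fa)+2\chi_\ft ,
\]
where $\chi_\ft$, the projection of $\chi$ to $\ft$, is central in $\m$. Thus $\dd_0$ acts by a scalar once an $\m$-type and an $\fa$-weight are fixed.

\subsection{Multiplicity spaces}
In a $\Q(q)$-vector space with a given basis, a subspace is \emph{constant} if it is spanned by $\Q$-linear combinations of basis elements. A linear map is \emph{constant} if its matrix has entries in $\Q$.

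By (F3), a based $\U$-subquotient is also a based $\Ui$-subquotient. Likewise, if $X$ is a based $\Ui$-subquotient of $M$, then $X\otimes V$ is one of $M\otimes V$.

Consider the exact functor $H(M)=M/\sum_{j\in\I_\bullet}F_jM$ on finite-dimensional $\U_{\I_\bullet}$-modules. Let $M$ be of tensor type. In a weight $\nu$ dominant for $\I_\bullet$, the subspace $\sum F_jM$ comes from the $\U_{\I_\bullet}$-types higher than $\nu$. In the other weights it is the whole weight space. So it is spanned by canonical basis elements \cite[27.1.8]{Lu94}. Being $\ipsi$-stable, it is spanned by the corresponding $\imath$canonical basis elements. We equip $H(M)$ with the images of the remaining ones.

\begin{lem}\label{lem:H}
Let $M,M',V$ be of tensor type. Suppose that $V$ has a based subquotient $L(\la)$ with $\langle j,\la\rangle\ge\dim M+\dim M'$ for all $j\in\I_\bullet$.
\begin{enumerate}
\item A $\Ui$-submodule $N\subset M$ is constant if $H(N\otimes V)\subset H(M\otimes V)$ is constant.
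\item A $\Ui$-homomorphism $f$ between based subquotients of $M$ and $M'$ is constant if $H(f\otimes1_V)$ is constant.
\end{enumerate}
\end{lem}

\begin{proof}
By exactness we may replace $V$ by $L(\la)$. Let $X$ be a $\Ui$-subquotient of $M$ or $M'$. The natural map $X\to H(X\otimes L(\la))$, $x\mapsto x\otimes\eta_\la$, has kernel $\sum_{j\in\I_\bullet}F_j^{\langle j,\la\rangle+1}X=0$. By (F3), $b^\imath\otimes\eta_\la$ is an $\imath$canonical basis element. This proves (2). Taking $X=M/N$ shows that $N$ is the preimage of $H(N\otimes L(\la))$, which proves (1).
\end{proof}

Call a simple module \emph{small} if it is trivial, or is minuscule or quasi-minuscule for one simple factor of $\g$. The sum of the small modules is a faithful self-dual $G$-module, so every $L(\la)$ occurs in a tensor product of them. By \cite[27.1.7, 27.1.8, 27.3]{Lu94}, every module of tensor type is a based subquotient of a tensor product of small modules.

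\section{Three systems of differential equations}\label{sec:ODE}

\subsection{}
Fix a real $u\in\fa$ which separates the $\fa$-weights and has $\al_i(u)>0$ for $i\in\I_\circ$. Its centralizer is $\m\oplus\fa$. Let $x_0$ be a positive multiple of $\rho_\bullet^\vee$, so small that $u+x_0$ lies in the open dominant chamber. Both $u$ and $x_0$ are fixed by $\tau$.

Let $V_1,\dots,V_n$ be $\g$-modules and $E=V_1\otimes\cdots\otimes V_n$. Superscripts indicate tensor factors, and an element without superscript acts on $E$ by the coproduct. Consider the following systems for an $E$-valued function $F$:
\begin{align}
dF&=\Big(\ii\,d\sum_jz_jx^{(j)}+h\sum_{j<k}\Omega^{jk}\dlog(z_k-z_j)+\frac h2\sum_{\al>0}C_\al\dlog\al(x)\Big)F,\tag{I}\\
dF&=\Big(\ii\sum_ju^{(j)}dz_j+h\sum_{j<k}\Omega^{jk}\dlog(z_k-z_j)\Big)F=:\omega_uF,\tag{II}\\
dF&=\Big(\omega_u+h\sum_{j<k}\Omega_\theta^{jk}\dlog(z_k+z_j)+h\sum_j\dd^{(j)}\dlog z_j\Big)F.\tag{III}
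\end{align}
Here $z_1<\dots<z_n$ are real and $x$ lies in the open dominant chamber. In (III) we require $z_1>0$.

Systems (I) and (II) are flat \cite{FMTV,MTL05}. With $u=0$, system (III) is the flat cyclotomic KZ system \cite{En07,DNTY23}. Adding $u$ preserves flatness, because $[u^{(j)}+u^{(k)},\Omega^{jk}]=0$ and $[u^{(j)}-u^{(k)},\Omega_\theta^{jk}]=0$. Systems (II) and (III) commute with $\m$.

For one module $V$, let $S(V)$ be the space of solutions of (I) restricted to $z_1=0$. These are the flat sections of the Casimir connection. They are homogeneous in $x$ of degree $h(C-C_\h)/2$.

\subsection{Growth in $h$}
Let $\Xi=\{h:\operatorname{Re}h\ge0,\ |h|\ge1\}$. Let $\cR$ be the ring of functions holomorphic near $\Xi$ and bounded on $\Xi$ by $Ke^{K|h|}$ for some $K$. It contains all real powers of $q$. Put $f^\dagger(h)=\overline{f(\bar h)}$, so that $q^\dagger=q^{-1}$. If $A$ is continuous on a compact interval, the transport of $F'=hAF$ has entries in $\cR$. We need two singular versions of this remark.

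\begin{lem}\label{lem:reg}
Consider $F'=h(A_1/\ep+A(\ep))F$ on $0<\ep\le1$, with $A_1$ real symmetric and $A$ real and continuous on $[0,1]$. Let $c$ be the least eigenvalue of $A_1$ and $\pi$ the projection onto its eigenspace. For $\operatorname{Re}h\ge0$ the map
\[
F(1)\longmapsto\lim_{\ep\to0}\ep^{-hc}\pi F(\ep)
\]
is defined. Its entries lie in $\cR$ and are fixed by $\dagger$.

Dually, let $v$ be a real eigenvector for the greatest eigenvalue $c'$. The solution asymptotic to $\ep^{hc'}v$ for imaginary $h$ continues to a solution with entries in $\cR$ fixed by $\dagger$.
\end{lem}

\begin{proof}
Put $G=\ep^{-hc}F$. Since $A_1-c\ge0$, we have $(\|G\|^2)'\ge-2K|h|\,\|G\|^2$. Hence $\|G(\ep)\|\le e^{K|h|}\|G(1)\|$, and we conclude by integrating $(\pi G)'=h\pi AG$. For slightly negative $\operatorname{Re}h$ the same computation gives $G=O(\ep^{-1/2})$, so the limit is holomorphic near $\Xi$. The last statement is the first one applied to the dual equation.
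\end{proof}

We call this limit the \emph{dominant coefficient} of $F$. The next lemma is the classical block diagonalization at an irregular point, with attention to the dependence on $h$.

\begin{lem}\label{lem:irr}
Let $D$ be Hermitian, and let $A(t)=A_1/t+O(t^{-2})$ be holomorphic at $\infty$. Suppose that the block diagonal part $A_0$ of $A_1$ with respect to $D$ is scalar on each eigenspace of $D$. There are constants $T,K$ such that, for all $h\in\C$, the equation
\[
dF/d\xi=(-D+A(\xi/h))F
\]
has unique fundamental solutions $F_\pm$ on the half planes $\mp\operatorname{Im}\xi\ge T(1+|h|)$ with $F_\pm e^{\xi D}\xi^{-hA_0}\to1$ as $\xi\to\infty$. They are holomorphic in $h$, and
\[
\|F_\pm e^{\xi D}\xi^{-hA_0}\|\le e^{K(1+|h|)}.
\]
After continuation through $\operatorname{Re}\xi\gg0$ we have $F_-=F_+\Sigma$, where $\Sigma-1$ strictly raises the eigenvalues of $D$.
\end{lem}

\begin{proof}
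Write $F=(1+X)G$ with $X$ off-diagonal. Then $G'=(-D+B)G$, with $B$ the block diagonal part of $A(1+X)$, provided that
\[
X'+[D,X]=A(1+X)-B-XB.
\]
Invert the left side on each block by integrating along horizontal lines, in the direction in which the exponential kernel decays. This inverse is bounded for the norm $\sup\|\xi X(\xi)\|$, uniformly in $h$. On the half plane, $\|A\|=O(|h/\xi|)=O(1/T)$. For large $T$ the contraction principle therefore gives a solution $X=O(|h/\xi|)$, holomorphic in $\xi$ and $h$.

It follows that $B=hA_0/\xi+O(|h/\xi|^2)$. Take $G$ block diagonal. Since $D$ and $A_0$ are scalar on each block, $\widehat G=Ge^{\xi D}\xi^{-hA_0}$ satisfies $\widehat G'=(B-hA_0/\xi)\widehat G$. The norm of this coefficient has integral $O(|h|^2/|\xi|)=O(|h|)$ along the vertical ray from $\xi$ to $\infty$. This gives existence and the bound. Uniqueness follows by letting $\operatorname{Re}\xi\to\pm\infty$.

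Finally $e^{-\xi D}\xi^{hA_0}\Sigma\,\xi^{-hA_0}e^{\xi D}\to1$ as $\operatorname{Re}\xi\to+\infty$ along a horizontal line. This gives the shape of $\Sigma$.
\end{proof}

\subsection{Limits for imaginary $h$}\label{sec:limits}
Until the end of Section~\ref{sec:Ui}, $h$ is imaginary, so that $q>0$. The three systems are then unitary, and their solution spaces are Hilbert spaces.

Let $P,P'$ be the transports of unitary connection forms $\omega,\omega+\beta$ along a path. Duhamel's formula gives $\|P-P'\|\le\int\|\beta\|$. If $\beta=dY$, an integration by parts gives
\[
\|P-P'\|\le\sup\|Y\|\,\Big(2+\int\|\omega\|+\int\|\omega+\beta\|\Big).
\]
Remove the factor $\exp(\ii\sum z_jx^{(j)})$ from $F$, with $x=u$ in (II) and (III). Each connection form becomes a sum of terms $Ae^{\ii\phi}\dlog p$. Here $A$ is constant, $p$ is one of $z_j$, $z_k\pm z_j$, $\al(x)$, $\al(x)(z_k-z_j)$, and the \emph{phase} $\phi$ is a constant multiple of $p$. Where $|\phi|$ is large, such a term is $dY$ with $Y=O(1/|\phi|)$.

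Take a polygonal path with a bounded number of sides, on which every $p$ lies between two fixed powers of a large number $R$. The connection forms have total variation $O(\log R)$ on it. Each of the following operations therefore changes the transport by at most a negative power of $R$:
\begin{enumerate}
\item[(a)] dropping the terms whose phases exceed a positive power of $R$ in absolute value along the path;
\item[(b)] changing the connection by a form whose total variation is at most a negative power of $R$.
\end{enumerate}
We write $\approx$ for equality up to an error tending to $0$. Rules (a) and (b) show that the limits below exist, are unitary, and solve the stated limiting systems. They converge at a polynomial rate. Consequently an iterated limit may be computed by taking all the scales to be suitable powers of one parameter $R$.

\emph{Separation.} For $F_j\in S(V_j)$, let $a(F_1\otimes\cdots\otimes F_n)$ be the solution of (I) with
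\[
F\approx e^{\ii\sum z_jx^{(j)}}\prod_{j<k}(z_k-z_j)^{h\Omega_\h^{jk}}\ F_1(x)\otimes\cdots\otimes F_n(x)
\]
when the points move far apart.

\emph{Restriction.} Put $C_\bullet=\sum C_\al$, summed over the positive roots of $\g_\bullet$. A solution $F$ of (I) gives the solution $rF=\lim_{\ep\to0}\ep^{-hC_\bullet/2}F(z,u+\ep x_0)$ of (II). In particular we have $r:S(V)\to V$.

\emph{Translation.} For a solution $F$ of (II), let $wF$ be the solution of (III) with
\[
(wF)(z_1+t,\dots,z_n+t)\approx(2t)^{h\dd_0}e^{\ii tu}F(z),\qquad t\to+\infty .
\]
Indeed, the coefficient of $dt$ in (III) is $\ii u+h\dd/t+O(t^{-2})$, and at fixed $t$ the system differs from (II) by $O(1/t)$.

\emph{Fusion.} Let consecutive points $z_j,\dots,z_k$ approach one another at scale $\ep$, with fixed ratios. In each system $F\approx\ep^{h\sum\Omega^{st}}F'$, the sum being over $j\le s<t\le k$. Here $F'$ solves the same system with the single module $V_j\otimes\cdots\otimes V_k$ at the common point.

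Near a collision, (b) splits the system into the fused system and the KZ system of the cluster. The latter is $\g$-linear and commutes with the former. Therefore fusion commutes with $r$ and $w$. Changing the ratios, or fusing in stages, alters it by a $\g$-linear automorphism of the cluster. Applying $a$ and then fusing all points gives
\[
J:S(V_1)\otimes\cdots\otimes S(V_n)\longrightarrow S(E).
\]
By (a), distant clusters interact only through $\Omega_\h$. Hence applying $a$ and fusing a cluster is the same as applying $J$ to that cluster and then applying $a$. In particular, $J$ is associative up to $\g$-linear automorphisms.

All these maps are natural in the $V_j$ and holomorphic in $h$ near the imaginary axis. For $a$ and $w$ this follows from Lemma~\ref{lem:irr}, and for the others from the Frobenius method. So we may pass freely between identities for imaginary $h$ and identities of Taylor series at $h=0$.

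\section{The quantum group acting on solutions}\label{sec:U}

\subsection{}
Let $\cH$ be the algebra of endomorphisms of the functor $S$. Evaluation at a base point identifies it with $\prod_V\End V=\C[G]^*$, the product being over the simple modules. It has a coproduct $\Delta(X)=J^{-1}XJ$, which is the usual one at $h=0$. Tensor products of such algebras are always completed. The elements $K_\mu=q^\mu$, acting by weights, are group-like.

Let $v$ lie in the closed dominant chamber. Let $\fl=\fl'\oplus\mathfrak z$ be its centralizer, with $\fl'$ semisimple and $\mathfrak z$ central. A prime denotes a construction for $\fl'$. Define a unitary map $\rho_v:S(V)\to S'(V)$ by $F(v+\ep y)\approx(\rho_vF)(\ep y)$, for $y$ in the chamber of $\fl'$. For example, $rF=(\rho_uF)(x_0)$.

\begin{lem}\label{lem:Levi}
The maps $\rho_vJ$ and $J'(\rho_v\otimes\rho_v)$ differ by an $\fl$-linear automorphism of $V_1\otimes V_2$. Hence conjugation by $\rho_v$ gives a homomorphism $\cH'\to\cH$ which respects coproducts.
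\end{lem}

\begin{proof}
Let $F=a(F_1\otimes F_2)$ and $z=(0,s)$. With $s=R^2$, move $x$ to $v+y/R$. Then decrease $s$ to $R^{1/2}$. The phases of the roots outside $\fl$ stay large, so by (a)
\begin{equation}\label{eq:Levi}
F(z,v+y/R)\approx e^{\ii\sum z_jv^{(j)}}s^{h\Omega_{\mathfrak z}}\ a'(\rho_vF_1\otimes\rho_vF_2)(z,y/R).
\end{equation}
At $s=R^{1/2}$ the phases of $\fl'$ are small. The last factor is then asymptotic to $s^{h\Omega_{\fl'}}J'(\rho_vF_1\otimes\rho_vF_2)(y/R)$. Finally decrease $s$ to $1/R$. By (b) we may replace $x$ by $v$ on this segment, after which the transport commutes with $\fl$.
\end{proof}

\subsection{Rank one}
Let $\g=\mathfrak{sl}_2$, with root $\al_i$ and Chevalley generators $e,f$. Put $k=h(i\cdot i)/2$ and $y=\al_i(x)$, so that $q_i=e^{\pi\ii k}$.

\begin{lem}\label{lem:sl2}
The algebra $\U$ acts naturally on the spaces $S(V)$. This action respects coproducts, and $\wp$ is the adjunction. If $v$ is a highest weight vector of weight $n$, then $F_i^{(n)}(y^{nk/2}v)=y^{nk/2}f^{(n)}v$. For $n=2$ we have
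\begin{equation}\label{eq:gamma}
F_i(y^kv)=\gamma(k)\,y^{2k}fv,\qquad\gamma(k)=\frac{e^{-\pi\ii k/2}\,4^{-k}\sqrt\pi}{\Gamma(k+\frac12)}.
\end{equation}
\end{lem}

\begin{proof}
Let $V=\C^2$, and let $\U$ act on the basis $y^{k/2}v_\pm$ of $S(V)$ in the standard way. Put $s=z_2-z_1$ and $t=sy/2$. Write a weight zero solution of (I) as $s^{-k/2}y^k(f_1\,v_+\otimes v_-+f_2\,v_-\otimes v_+)$. Then $f_1,f_2$ depend only on $t$, and
\[
f_1'=-\ii f_1+kf_2/t,\qquad f_2'=\ii f_2+kf_1/t .
\]
The solution which is symmetric at $t=0$ is given by Bessel functions:
\[
f_1+f_2=\sqrt t\,J_{k-1/2}(t),\qquad f_2-f_1=\ii\sqrt t\,J_{k+1/2}(t).
\]
At infinity, $\sqrt{2\pi}\,(f_1,f_2)\approx(q_i^{1/2}e^{-\ii t},\,q_i^{-1/2}e^{\ii t})$. Thus $J$ matches the symmetric square with the span of $v_+\otimes v_+$, $v_-\otimes v_-$ and $v_+\otimes v_-+q_i^{-1}v_-\otimes v_+$. This span is the three-dimensional $\U$-submodule. By unitarity $J$ also matches the trivial submodules.

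By associativity, $J$ transports the quantum cups and caps, in any position, to $\g$-linear maps between tensor powers of $V$. Cups and caps generate all the $\U$-linear maps. Comparing dimensions, $J$ identifies the $\U$-linear maps with the $\g$-linear ones. So the action of $\U$ on the spaces $S(V)^{\otimes n}\cong S(V^{\otimes n})$ is natural, and passes to direct summands.

The claim on $\wp$ holds on $S(V)$, hence on its tensor powers. The formula for $F_i^{(n)}$ is read off from $v_\pm^{\otimes n}$. Formula \eqref{eq:gamma} follows from $J_{k-1/2}(t)\sim(t/2)^{k-1/2}/\Gamma(k+\frac12)$.
\end{proof}

\subsection{}
For general $\g$, apply Lemma~\ref{lem:Levi} at the point $v$ with $\al_i(v)=0$ and $\al_j(v)=1$ for $j\neq i$. Together with Lemma~\ref{lem:sl2}, this defines $E_i,F_i\in\cH$. An extremal vector $v_\nu$ of a simple module, normalized by divided powers, gives the section
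\[
\mathbf v_\nu(x)=\prod_{\al>0}\al(x)^{h|(\al,\nu)|/2}\,v_\nu .
\]

\begin{prop}\label{prop:U}\leavevmode
\begin{enumerate}
\item The elements $E_i,F_i,K_\mu$ define an action of $\U$ on each $S(V)$. The map $J$ is $\U$-linear, and $\wp$ is the adjunction.
\item On $S(V)$, the operators $rXr^{-1}$ with $X\in\U_{\I_\bullet}$ lie in the image of $U(\g_\bullet)$.
\item If $\nu$ is extremal and $n=\langle i,\nu\rangle\ge0$, then $F_i^{(n)}\mathbf v_\nu=e^{ch}\mathbf v_{s_i\nu}$ and $E_i^{(n)}\mathbf v_{s_i\nu}=e^{-ch}\mathbf v_\nu$ for some $c\in\R$.
\item Let $V$ be small of highest weight $\la$, and identify $L(\la)$ with $S(V)$ by $\eta_\la\mapsto\mathbf v_\la$. For a canonical basis element $b$ and $\ii h>0$, put
\[
\tilde b(x)=(\ii h)^{-h(\la,\rho)}\,b(\ii hx).
\]
The entries of $\tilde b(x)$ continue to elements of $\cR$ fixed by $\dagger$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $X\in\cH[[h]]$ has weight $\beta\ne0$ and $\Delta X=X\otimes K_\mu+K_{\mu'}\otimes X$. Its first nonzero Taylor coefficient is a primitive element of $\C[G]^*$, so it lies in $\g_\beta$. Hence such elements form a $\C[[h]]$-module of rank at most $\dim\g_\beta$. It follows that $[E_i,F_j]$ for $i\ne j$ and the Serre elements vanish, which proves (1). It also follows that $E_j,F_j$ for $j\in\I_\bullet$ are multiples of the images of the generators constructed for $\g_\bullet$. This proves (2).

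On an extremal weight space, $\rho_v$ multiplies the normalized section by the $h$-th power of a positive constant. So (3) follows from Lemma~\ref{lem:sl2}.

In (4), if $b$ is extremal then $\tilde b=b$, and (3) applies. Otherwise $V$ is quasi-minuscule and $b=F_i\eta_{\al_i}$ for a short simple root $\al_i$. By \eqref{eq:gamma}, $b$ is $e^{ch}\gamma(k)$ times a solution with the greatest exponent at the wall $\al_i=0$ in the zero weight space. Lemma~\ref{lem:reg} applies to that solution. Homogeneity gives $\tilde b=(\ii h)^kb$. Finally,
\[
(\ii h)^k\gamma(k)=\sqrt\pi\,(h/4)^k/\Gamma(k+\tfrac12)
\]
is fixed by $\dagger$, and lies in $\cR$ by Stirling's formula.
\end{proof}

\section{The $\imath$quantum group acting on solutions}\label{sec:Ui}

\subsection{}
For one module, (III) reads $F'=(\ii u+h\dd/z)F$. Define a unitary map $\Psi:S(V)\to V$ by
\[
(wrF)(z)\approx z^{h\dd}\,\Psi F,\qquad z\to0 .
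\]
Then $\Psi r^{-1}$ commutes with $\m$. Let $\hU(\kk)$ and $\hU(\m)$ be the closures of the enveloping algebras in $\prod_V\End V$, and put
\[
\cB=\Psi^{-1}\hU(\kk)\Psi\subset\cH .
\]
This algebra is stable under adjoints. By Proposition~\ref{prop:U}(2) it contains $\ft$ and $\U_\m$.

Replacing $(u,x_0)$ by $(yu,yx_0)$, with $y>0$, replaces $\Psi$ by
\begin{equation}\label{eq:scale}
y^{h\cc}\,y^{-h(\dd_0+C_\h/2)}\,\Psi .
\end{equation}
This follows from the homogeneity of $S(V)$ and the substitution $z\mapsto yz$. Since $\dd_0+C_\h/2\in U(\m)$, the extra factor lies in $\hU(\kk)$. Neither $\cB$ nor $\Psi^{-1}\cc\Psi$ is affected.

\begin{lem}\label{lem:corner}
Let $E_1=V_1\otimes\cdots\otimes V_m$ and $E_2=V_{m+1}\otimes\cdots\otimes V_n$. For $f\in\bigotimes_{j\le m}S(V_j)$ and $g\in\bigotimes_{j>m}S(V_j)$, the solution $F=wra(f\otimes g)$ satisfies
\[
F(\ep z_1,\dots,\ep z_m,z_{m+1},\dots,z_n)\approx\ep^{h(\cc_{E_1}-\frac12\sum_{j\le m}C^{(j)})}\ Z\,(L\Psi Jf\otimes rJg)
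\]
as $\ep\to0$. Here $L$ is a $\kk$-linear unitary automorphism of $E_1$, equal to $1$ if $m=1$. The element $Z\in\hU(\kk)\otimes\End E_2$ is unitary and does not depend on $V_1,\dots,V_m$.
\end{lem}

\begin{proof}
First let $m=1$ and $n=2$. Below, $\mu,\mu',\mu''$ denote unitary elements of $\hU(\m)\otimes\End V_2$ which depend on the position.

Start at $z_1=R^2$, $z_2=R^2+R$. By \eqref{eq:Levi} with $v=u$, there we have
\[
ra(f\otimes g)\approx e^{\ii\sum z_ju^{(j)}}(z_2-z_1)^{h\Omega_\fa}\,\mu\,(rf\otimes rg).
\]
The definition of $w$ now gives
\begin{equation}\label{eq:far}
F\approx e^{\ii\sum z_ju^{(j)}}\Big(\frac{z_2-z_1}{z_2+z_1}\Big)^{h\Omega_\fa}\prod_j(2z_j)^{-hC_\fa^{(j)}/2}\ \mu'\,(rf\otimes rg).
\end{equation}

Move in a straight line to $z_1=R$, $z_2=R^2$. By (a) we may replace $\Omega$, $\Omega_\theta$, $\dd$ by $\Omega_\m+\Omega_\fa$, $\Omega_\m-\Omega_\fa$, $\dd_0$. The explicit factor in \eqref{eq:far} solves the $\fa$-part of the resulting system. The remaining part has coefficients in $U(\m)\otimes U(\m)$. So \eqref{eq:far} persists, and at the endpoint it reads
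\[
F\approx e^{\ii z_1u^{(1)}}(2z_1)^{h\dd_0^{(1)}}\mu''\,(rf\otimes rg).
\]

Next decrease $z_1$ to $1/R$. By (b), the transport is that of the one-point equation for $V_1$, which commutes with $\m$. We obtain $F\approx z_1^{h\dd^{(1)}}\mu''(\Psi f\otimes rg)$.

Finally bring $z_2$ to the required position. As long as $z_2\ge R^{-1/2}$, rule (b) lets us replace the coefficient of $dz_2$ by
\[
\ii u^{(2)}+h(2\Omega_\kk+\dd^{(2)})/z_2\ \in\ U(\kk)\otimes\End V_2 .
\]
This commutes with $\dd^{(1)}$. Letting $R\to\infty$ proves the case $n=2$.

In general, fuse each of the two groups of points and apply the case $n=2$ to $E_1,E_2$, as \S\ref{sec:limits} allows. Then undo the fusions while the first group stays at scale $\ep$. By (b), moving the first group is governed by (III) on $E_1$ with $u=0$, whose coefficients are $\kk$-linear. Moving the second group is governed by coefficients in $U(\kk)\otimes\End E_2$. These two transports contribute to $L$ and to $Z$ respectively.
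\end{proof}

\begin{cor}\label{cor:coideal}
We have $\Delta(\cB)\subset\cB\otimes\cH$.
\end{cor}

\begin{proof}
In the two-point argument, continue to $z_2=R^{-1/2}$. From there we may fuse the two points at the scale $R^{-1/2}$, where $u$ is negligible and the transport commutes with $\kk$. So $\Psi J=L'Z'(\Psi\otimes r)$, with $L'$ a $\kk$-linear automorphism of $V_1\otimes V_2$ and $Z'\in\hU(\kk)\otimes\End V_2$. For $X\in\hU(\kk)$, the operator $(L'Z')^{-1}X(L'Z')$ on $V_1\otimes V_2$ therefore lies in $\hU(\kk)\otimes\End V_2$.
\end{proof}

\subsection{Identification of the coideal}
We now expand in powers of $h$. Then $\cB$ is a direct summand of the $\C[[h]]$-module $\cH[[h]]$, and reduces modulo $h$ to $\hU(\kk)=\C[K]^*$. Here $K\subset G$ is the connected subgroup with Lie algebra $\kk$.

\begin{lem}\label{lem:formal}
For $i\in\I_\circ$ there is a unique $s_i\in\C[[h]]$ with $F_i+s_iY_i\in\cB$.
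\end{lem}

\begin{proof}
Consider $B=F_i+sY_i+\kappa(\tK_i^{-1}-1)$, with $s,\kappa\in\C[[h]]$ and with $\kappa=0$ unless $\theta\al_i=-\al_i$. It has $\ft$-weight $-\al_i|_\ft$. For $s=\vs_i(1)$ it lies in $\cB$ modulo $h$. Suppose that $B\in\cB+h^nX$ with $n\ge1$. We show that $s$ and $\kappa$ can be corrected so as to increase $n$.

By (F1) and Corollary~\ref{cor:coideal},
\begin{equation}\label{eq:X}
\Delta X-X\otimes\tK_i^{-1}\in\cB\otimes\cH[[h]].
\end{equation}
Let $y$ be the class of $X$ in $\C[G]^*/\C[K]^*$, a functional on the ideal of $K$. Reducing \eqref{eq:X} modulo $h$ gives $y(fg)=y(f)g(1)$ for $f$ in this ideal. Hence
\[
y\in\g/\kk\cong\fa\oplus\bigoplus_{\beta(u)>0}\g_{-\beta}.
\]
Write $y=y_0+\sum y_\beta$ accordingly.

Antisymmetrize \eqref{eq:X}, project both factors to $\cH[[h]]/\cB$, and take the coefficient of $h$. The result is $\delta(y)=-\pi\ii\,y\wedge\al_i$ in $\bigwedge^2(\g/\kk)$, where $\delta$ is the cobracket given by $(\Delta-\Delta^{\rm op})/h$. The coproduct of $\U^-$ shows that $\delta(y_\beta)+\pi\ii\,y_\beta\wedge\beta\in\bigwedge^2\mathfrak n^-$, and $\delta(y_0)=0$. Let a bar denote projection to $\fa$. Comparing the components involving $\fa$, we get
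\[
y_0\wedge\bar\al_i=0,\qquad y_\beta\wedge(\bar\beta-\bar\al_i)=0 .
\]
Since $y$ has $\ft$-weight $-\al_i|_\ft$, only $\beta=\al_i$ can occur, and $y_0=0$ unless $\theta\al_i=-\al_i$.

The classes of $Y_i$ and $(\tK_i^{-1}-1)/h$ in $\g/\kk$ are nonzero elements of $\g_{-\al_i}$ and $\C\bar\al_i$ respectively. So we can cancel $y$ by changing $s$ by a multiple of $h^n$ and $\kappa$ by a multiple of $h^{n-1}$. In the limit $B\in\cB$. The pair $(s,\kappa)$ is unique, because those two classes are independent.

Suppose $\theta\al_i=-\al_i$. The torus element which changes the signs of $E_i,F_i$ and fixes the other generators preserves $\kk$, and fixes $\chi$ by Lemma~\ref{lem:chi}. It thus normalizes $\cB$, and uniqueness gives $\kappa=-\kappa$.
\end{proof}

To compute $s_i$ we use a half turn around the origin. Let $V^\theta$ be the module $V$ twisted by $\theta$. If $F$ solves the one-point equation (III) for $V$, then $z\mapsto F(e^{\pi\ii}z)$ solves it for $V^\theta$. The resulting map is
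\[
\cK=\Psi^{-1}q^{\dd}\Psi:S(V)\longrightarrow S(V^\theta),
\]
and it commutes with $\cB$. Apply Lemma~\ref{lem:irr} with $\xi=-\ii z$ on each $\m$-isotypic component. It shows that
\begin{equation}\label{eq:K}
r\cK r^{-1}=q^{\dd_0}+(\text{terms strictly raising the eigenvalue of $u$ on $V$}).
\end{equation}

\begin{prop}\label{prop:Ui}
After replacing $E_i,F_i$ by $e^{c_ih}E_i,e^{-c_ih}F_i$ for suitable real numbers $c_i$, we have $\Ui\subset\cB$. On each $S(V)$, the two algebras have the same image over $\C((h))$.
\end{prop}

\begin{proof}
Put $\cK_0=r^{-1}q^{\dd_0}r$. Since $\cK$ commutes with $F_i+s_iY_i$, the terms of lowest degree in \eqref{eq:K} give
\[
\cK_0F_i=s_iY_i\cK_0 .
\]
Apply this to the highest weight vector of the $i$-th fundamental module. Only extremal vectors occur. On these, $T_{w_\bullet}$ acts by a product of divided powers, up to a sign and a power of $q$. By Proposition~\ref{prop:U}(3), every matrix entry involved is a constant times an exponential $e^{ch}$. The element $\chi$ enters only through the factor $q^{2\chi_\ft}$ of $q^{\dd_0}$. Therefore
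\[
s_i=\vs_i(1)\,e^{c_i'h}\,q^{-2(\al_i,\chi)},
\]
where $c_i'\in\C$ is computed from data invariant under $\tau$. Thus $c_i'=c'_{\tau i}$. By Lemma~\ref{lem:chi}, $s_i=e^{2c_ih}\vs_i$ with $c_i=c_{\tau i}\in\C$.

Choose $x\in\fa$ with $\al_i(x)=c_i$ for $i\in\I_\circ$, and put $t=e^{hx}$. Then $t\Ui t^{-1}\subset\cB$. The elements $tB_it^{-1}$, $(K_\mu-1)/h$ for $\theta\mu=\mu$, and $E_j,F_j$ for $j\in\I_\bullet$ reduce modulo $h$ to generators of $\kk$. The two images agree by Nakayama's lemma.

It remains to see that $x$ is real. For imaginary $h$, both $\cB$ and $\Ui$ are stable under adjoints, by (F2). Hence $tt^*=e^{h(x-\bar x)}$ normalizes $\cB$, where the bar now denotes complex conjugation. The uniqueness in Lemma~\ref{lem:formal} gives $\al_i(x-\bar x)=0$ for all $i\in\I_\circ$.
\end{proof}

We adopt this normalization from now on. Since the $c_i$ are real, Proposition~\ref{prop:U} remains valid.

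\subsection{Levels}

\begin{prop}\label{prop:level}
Every finite-dimensional $\U$-module $M$ has a decomposition $M=\bigoplus M[\ell]$ over $\Q(q)$ which becomes the eigenspace decomposition of $\Psi^{-1}\cc\Psi$. It is preserved by all $\Ui$-homomorphisms. If $M$ is a tensor product of simple modules, then:
\begin{enumerate}
\item $M[\ell]$ is stable under $\ipsi$;
\item the projection onto $M[\ell]$ is regular at $q=\infty$, and its value there is diagonal in the canonical basis.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:Ui}, the projections exist over $\C((h))$ and are central in the image of $\Ui$. So they commute with $\Ui$-homomorphisms. Being central, they are self-adjoint for the contravariant form.

Let $M=L(\la)$. The vector $\eta^\bullet_\la$ has the greatest eigenvalue of $u$, so by \eqref{eq:K} the map $\cK$ sends it to a lowest weight vector. By (F4), $\cK$ is proportional to $\mathcal T$. Composing two such maps, we find that a scalar multiple $Z$ of $\Psi^{-1}q^{2\cc}\Psi$ is an automorphism of the $\A$-form of $M$.

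The ratios $q^{2(\ell-\ell')}$ of the eigenvalues of $Z$ are algebraic over $\Q(q)$, so they are powers of some $q^{1/N}$. Taking the trace shows that the eigenvalues lie in $\Q(q^{1/N})$. Taking the determinant shows that they lie in $\pm q^{\Z/N}$. Distinct eigenvalues have distinct exponents, so each is fixed by the Galois group over $\C(q)$, and lies in $\pm q^\Z$. Hence the projections are defined over $\Q(q)$, first for $L(\la)$ and then for all $M$.

Differences of distinct eigenvalues are units in $\Z((q^{-1}))$. So the projections on $L(\la)$ have entries in that ring. The canonical basis is orthonormal at $q=\infty$. A self-adjoint projection is therefore regular there, and its value is a symmetric idempotent matrix. Such a matrix with integer entries is diagonal. This proves (2) for $L(\la)$. It follows for $M$, because some isomorphism $M\cong\bigoplus L(\la)$ identifies the crystal bases \cite[Theorem 3]{Ka91}.

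For (1), extend $\ipsi$ to $M\otimes\C((h))$ by $h\mapsto-h$. It normalizes the image of $\Ui$, so it permutes the central idempotents. These preserve the $\C[[h]]$-span of the $\imath$canonical basis, on which $\ipsi$ is the identity modulo $h$. Commuting idempotents which agree modulo $h$ are equal.
\end{proof}

\section{$\imath$Canonical bases and levels}\label{sec:main}

\subsection{The $\imath$canonical basis as a family of solutions}
Let $V_1,\dots,V_n$ be small $\g$-modules, $E$ their tensor product, and $\mathbf E$ the corresponding based $\U$-module. Put $Q=H(\mathbf E)$, and let $Q_\C$ be the complex span of its basis. Let $E^+\subset E$ be the space of $\m$-highest weight vectors.

For $h\in\Xi$, replace the coefficient $\ii$ by $-h$ in (I), (II) and (III). We call the results the \emph{scaled systems}. Their connection forms are $h$ times real symmetric forms independent of $h$. For $h=-\ii y$ with $y>0$, they are the original systems with $(x,u,x_0)$ replaced by $(yx,yu,yx_0)$. We identify a solution with its value at a base point.

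\begin{prop}\label{prop:Phi}
There is a linear map $\Phi(h)$ from $Q_\C$ to the $E^+$-valued solutions of the scaled system \textup{(III)} with the following properties.
\begin{enumerate}
\item Its entries lie in $\cR$.
\item For $h=-\ii y$, it is induced by $wra$ for $(yu,yx_0)$, followed by orthogonal projection to $E^+$, up to a scalar of modulus one. There it is invertible, and it is bounded as $y\to\infty$.
\item We have $\Phi^\dagger=\Phi P$, where $P$ is a unipotent matrix of meromorphic functions.
\end{enumerate}
\end{prop}

\begin{proof}
We continue each of the three maps to $\Xi$.

\emph{The map $a$.} Fix a generic real point $(z,x)$ and restrict the scaled system (I) to the line $(sz,x)$. With $\xi=hs$, Lemma~\ref{lem:irr} applies to $D=\sum z_jx^{(j)}$ and $A_0=\sum_{j<k}\Omega_\h^{jk}$. Indeed, the eigenspaces of $D$ are tensor products of weight spaces. Send a pure tensor $b_1\otimes\cdots\otimes b_n$ of canonical basis elements to the solution
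\[
F_+(hs)\,h^{-hA_0}\prod_{j<k}(z_k-z_j)^{h\Omega_\h^{jk}}\ \tilde b_1(x)\otimes\cdots\otimes\tilde b_n(x).
\]
At $\xi=-\ii T(1+|h|)$ we have $T\le|s|\le2T$ and $|\arg s|\le\pi$. There the solution is $O(e^{K|h|})$, by Lemma~\ref{lem:irr} and Proposition~\ref{prop:U}(4). The transport to $s=1$ follows a path of bounded length away from $s=0$. So we obtain a matrix $\hat a$ over $\cR$.

\emph{The map $r$.} Restrict to $x=u+\ep x_0$. The residue at $\ep=0$ is $C_\bullet/2$. On a $\ft$-weight space of $E$ which meets $E^+$, the least eigenspace of $C_\bullet$ is its intersection with $E^+$. Let $\hat r$ be the dominant coefficient on these weight spaces, and zero on the others. By Lemma~\ref{lem:reg}, it is a matrix over $\cR$ with $\hat r^\dagger=\hat r$.

\emph{The map $w$.} Restrict the scaled system (III) to $(z_1+t,\dots,z_n+t)$ and to one $\ft$-weight space of $E^+$. With $\xi=ht$, Lemma~\ref{lem:irr} applies to $D=u$ and $A_0=\dd_0$. The hypothesis holds because the $\m$-type is fixed and $u$ separates $\fa$-weights. Continue $F_+(ht)(2/h)^{h\dd_0}$ along an arc to the positive axis, and then to $t=0$. As before we obtain a matrix $\hat w$ over $\cR$.

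Let $\Pi(q)$ be the matrix expressing the $\imath$canonical basis of $\mathbf E$ in pure tensors, and put $\Phi=\hat w\hat r\hat a\,\Pi(q)$. For $h=-\ii y$ this is the map described in (2). By Proposition~\ref{prop:U}(2) and the compatibility of $r$ with fusion, $ra$ matches $\U_{\I_\bullet}$-types with $\g_\bullet$-types. So the kernel of $\Phi$ is $\sum_{j\in\I_\bullet}F_j\mathbf E$. This subspace is spanned by basis elements, and by analytic continuation $\Phi(h)$ kills them for every $h$. Thus $\Phi$ factors through $Q_\C$. As $q=e^{\pi y}\to\infty$, the norms of the $\imath$canonical basis elements tend to $1$. This proves (1) and (2).

For (3), order the weight tuples $(\nu_1,\dots,\nu_n)$ first by $\sum\nu_j(u)$ and then by $\sum z_j\nu_j(x)$. The nonconstant terms of $\Upsilon$ raise the first quantity. The nonconstant terms of the quasi-$R$-matrix, which lie in $\U^-\otimes\U^+$, preserve the first and raise the second. Hence $\Pi(q)$ is unitriangular for this order.

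The operation $\dagger$ exchanges $F_+$ and $F_-$ and fixes the $\tilde b_j$. By Lemma~\ref{lem:irr}, $\hat a^\dagger=\hat a\Sigma_1$ with $\Sigma_1$ unitriangular in the same direction as $\Pi(q)$. Likewise $\hat w^\dagger=\hat w\Sigma_2$, where $\Sigma_2-1$ strictly raises the eigenvalue of $u$. The generically invertible map $\Phi_1=\hat r\hat a\,\Pi(q):Q_\C\to E^+$ identifies the filtrations by eigenvalues of $u$. Let $P_1$ be the submatrix of $\Pi(q)^{-1}\Sigma_1\Pi(q^{-1})$ indexed by the basis of $Q$. Then $\Phi^\dagger=\Phi P$ with $P=(\Phi_1^{-1}\Sigma_2\Phi_1)P_1$, a product of two unitriangular matrices.
\end{proof}

\subsection{A criterion for constancy}
We use Carlson's theorem \cite[\S5.8]{Ti39} in the following form: if $f\in\cR$ and $f(\pm\ii y)=O(e^{-\delta y})$ for some $\delta>0$, then $f=0$. To reduce this to the usual statement on a half plane, apply the Phragm\'en--Lindel\"of principle in the two quadrants. It gives $f(h)=O(e^{K\operatorname{Re}h-\delta|\operatorname{Im}h|})$, and we may then restrict to $\operatorname{Re}h\ge1$.

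\begin{lem}\label{lem:Carlson}
Let $Q$ be a $\Q(q)$-space with a finite basis, and let $N$ be a subspace of codimension $p$, stable under the bar involution fixing the basis. Let $\varphi\neq0$ be a linear form on $\bigwedge^pQ_\C$ with coordinates in $\cR$. Suppose that:
\begin{enumerate}
\item on $-\ii[1,\infty)$, the form $\varphi$ is bounded and is generically a multiple of the Pl\"ucker covector of $N$;
\item $\varphi^\dagger=\varphi\circ P$ for some unipotent matrix $P$ of meromorphic functions.
\end{enumerate}
Then $\varphi^\dagger=\varphi$, and $N$ is constant.
\end{lem}

\begin{proof}
Choose the Pl\"ucker covector $\omega(q)$ with coprime coordinates in $\Q[q,q^{-1}]$. Then $\varphi=f\omega$ on $\Xi$, and $f\in\cR$ by B\'ezout's identity. Since $N$ is bar-stable, $\omega(q^{-1})$ is proportional to $\omega(q)$. So $\varphi^\dagger$ is proportional to $\varphi$. By (2), $\varphi$ is an eigenvector of a unipotent operator, whence $\varphi^\dagger=\varphi$. Thus $\varphi$ is bounded on both halves of the imaginary axis.

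Let $d_+$ and $d_-$ be the greatest and least exponents of $q$ in $\omega$. Then $fq^{d_+}$ is bounded on the lower half, where $q\to\infty$. Similarly $fq^{d_-}$ is bounded on the upper half, where $q\to0$. If $d_+>d_-$, the function $fq^{(d_++d_-)/2}$ decays exponentially in both directions, contrary to Carlson's theorem. Hence $\omega$ is a monomial times a rational vector.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
The level decomposition is functorial. So we may assume that $M$ is a tensor product of small modules, corresponding to $V_1,\dots,V_m$. Choose a second such tensor product $V$, corresponding to $V_{m+1},\dots,V_n$, as in Lemma~\ref{lem:H}. Apply Proposition~\ref{prop:Phi} to $\mathbf E=M\otimes V$, and put
\[
Q_{\ge\ell}=H(M[\ge\ell]\otimes V)\subset Q .
\]
This subspace is bar-stable by Proposition~\ref{prop:level}(1) and (F3). Let $p$ be its codimension.

Restrict the scaled system (III) on $E^+$ to the segment $(\ep z_1,\dots,\ep z_m,z_{m+1},\dots,z_n)$. Up to a scalar, its residue at $\ep=0$ is $\cc$ acting on $V_1\otimes\cdots\otimes V_m$. Let $E^+_{\ell'}$ be the $\ell'$-eigenspace of this operator in $E^+$. On $\bigwedge^pE^+$ the least eigenvalue of the residue is simple, with the real eigenline $\bigwedge^pE^+_{<\ell}$. Define $\varphi(b_1\wedge\cdots\wedge b_p)$ to be the dominant coefficient of $\Phi b_1\wedge\cdots\wedge\Phi b_p$.

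By Lemma~\ref{lem:reg} and Proposition~\ref{prop:Phi}, the coordinates of $\varphi$ lie in $\cR$, and $\varphi^\dagger=\varphi\circ\bigwedge^pP$. For $h=-\ii y$ the equation is unitary, so $\varphi$ is nonzero and bounded. Moreover, Lemma~\ref{lem:corner} and \eqref{eq:scale} show that $\Phi(Q_{\ge\ell})$ consists of the solutions whose component in $E^+_{<\ell}$ tends to $0$. So $\varphi$ is a multiple of the Pl\"ucker covector of $Q_{\ge\ell}$.

By Lemma~\ref{lem:Carlson}, $Q_{\ge\ell}$ is constant. By Lemma~\ref{lem:H}, $M[\ge\ell]$ is constant with respect to the $\imath$canonical basis. A constant subspace is determined by its value at $q=\infty$. There the canonical and $\imath$canonical bases agree, and the value is a coordinate subspace by Proposition~\ref{prop:level}(2). The theorem follows.\qed

\medskip
In particular, $M[\ge\ell]$ and $M[\ell]=M[\ge\ell]\cap M[>\ell]^\perp$ are graded by $\imath$weights. They are therefore $\Uidot$-submodules.

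\subsection{Proof of Theorem~\ref{B}}
First let $M$ and $M'$ be tensor products of small modules. Keep the above notation, use the same $V$ for both, and mark the objects attached to $M'$ with a prime.

Put $Q_\ell=Q_{\ge\ell}/Q_{>\ell}=H(\gr_\ell M\otimes V)$. Let $b_1,\dots,b_p$ be the basis elements of $Q$ outside $Q_{\ge\ell}$. On $\bigwedge^{p+1}E^+$, the least eigenspace of the residue is $\bigwedge^pE^+_{<\ell}\otimes E^+_\ell\cong E^+_\ell$. Sending $b$ to the dominant coefficient of $\Phi b_1\wedge\cdots\wedge\Phi b_p\wedge\Phi b$ defines a map
\[
\Gamma:Q_\ell\longrightarrow E^+_\ell
\]
with entries in $\cR$, bounded on $-\ii[1,\infty)$. The identities $\varphi^\dagger=\varphi$ for all levels show that $P$ preserves the level filtration of $Q$. Hence $\Gamma^\dagger=\Gamma P_\ell$, where $P_\ell$ is the unipotent map induced on $Q_\ell$.

For $h=-\ii y$, the map $\Gamma$ is a nonzero multiple of the isomorphism induced by $Z(L\Psi J\otimes rJ)$ in Lemma~\ref{lem:corner}. The same element $Z\in\hU(\kk)\otimes\End E_2$ serves for $M$ and $M'$, and it commutes with $\kk$-linear maps of the first factor. Consider the map
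\[
\Hom(Q_\ell,Q'_\ell)\longrightarrow\Hom(E^+_\ell,E'^+_\ell),\qquad g\longmapsto\Gamma'g\operatorname{adj}(\Gamma),
\]
where $\operatorname{adj}$ is the adjugate matrix. Its entries lie in $\cR$ and are bounded on $-\ii[1,\infty)$. Applying $\dagger$ composes it with the unipotent map $g\mapsto P'_\ell gP_\ell^{-1}$.

Let $N$ be the space of maps $H(f\otimes1)$ with $f\in\Hom_{\Ui}(\gr_\ell M,\gr_\ell M')$. It is bar-stable by (F3). By Proposition~\ref{prop:Ui}, for generic $h=-\ii y$ the map above takes $N$ onto the space of maps induced by $\kk$-homomorphisms of the first factor. That space is real and independent of $h$. Pulling back its Pl\"ucker covector gives a form to which Lemma~\ref{lem:Carlson} applies. So $N$ is constant, and by Lemma~\ref{lem:H}(2) so is $\Hom_{\Ui}(\gr_\ell M,\gr_\ell M')$. Preserving $\imath$weights is a constant linear condition. Clearing denominators proves (1) for these $M,M'$.

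Identify $\gr_\ell M$ with $M[\ell]$. By Proposition~\ref{prop:level}(2), its basis is orthonormal at $q=\infty$. The algebra $\End_{\Uidot}(\gr_\ell M)$ is constant and stable under adjoints. Evaluating at $q=\infty$ shows that it is stable under matrix transposition. The image of $\Uidot$ is its commutant, so it too is stable under transposition. Hence, if a subset of the basis spans a submodule, so does its complement. This proves (2) for these $M$.

For an arbitrary $M$ of tensor type, $\gr_\ell M$ is a based subquotient of a layer already treated. It is thus a based direct summand, and (1) and (2) follow in general.

Finally, decompose $1$ into primitive idempotents in the semisimple $\Q$-algebra of constant endomorphisms of $\gr_\ell M$. They remain primitive over $\Q(q)$, so they cut out simple summands. For each simple $X$, choose one such summand isomorphic to $X$, in some $\gr_\ell M$. Let $\Delta^\imath(X)$ be the $\Q[q,q^{-1}]$-span of its constant vectors. It is stable under the integral form of $\Uidot$. By (1), any two isomorphic summands are isomorphic by a constant map. This proves (3).\qed

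\section{Cells in the modified $\imath$quantum group}\label{sec:PW}

\subsection{}
Let $v_{\la,\mu}=\eta^\bullet_\la\otimes\eta_\mu$ and $L^\imath(\la,\mu)=\U v_{\la,\mu}$. This module is of tensor type \cite[Theorem 2.2]{BW21}. Fix an $\imath$weight $\zeta$, and consider only pairs $(\la,\mu)$ for which $v_{\la,\mu}$ has $\imath$weight $\zeta$. We need two known facts.

\begin{enumerate}
\item[(F5)] Finitely many $\imath$canonical basis elements of $\Uidot\mathbf 1_\zeta$ send $v_{\la,\mu}$ to distinct $\imath$canonical basis elements, provided $\la,\mu\gg0$ \cite[Theorem 7.2]{BW21}.
\item[(F6)] Let $x$ be a vector of $\imath$weight $\zeta$ in a finite-dimensional $\U$-module. For some $(\la,\mu)$ there is a $\Uidot$-homomorphism from $L^\imath(\la,\mu)$ to that module with $v_{\la,\mu}\mapsto x$. This is Watanabe's theorem that integrable $\U$-modules are integrable over $\Ui$ \cite{Wa24b}.
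\end{enumerate}
In (F6) we may take $\la,\mu$ as large as we please, by composing with the maps of the projective system in \cite[Proposition 7.1]{BW21}.

\subsection{Proof of Theorem~\ref{C}}
Let $\sum_ba_bb\in\Uidot[\ge\ell]\mathbf 1_\zeta$, where the $b$ are distinct basis elements and $a_b\ne0$. For $\la,\mu\gg0$ we have $\sum a_bbv_{\la,\mu}\in L^\imath(\la,\mu)[\ge\ell]$. By (F5) and Theorem~\ref{A}, each $bv_{\la,\mu}$ lies in that submodule. Let $x$ be a vector of $\imath$weight $\zeta$ in a simple module $X$ of level less than $\ell$. By (F6) it is the image of some such $v_{\la,\mu}$ under a homomorphism to $X$. This homomorphism kills $L^\imath(\la,\mu)[\ge\ell]$. Hence $bx=0$, which proves (1).

On the simple $K$-module of highest weight $\nu$, the element $\cc$ acts by $|\nu+\rho_\kk+\chi|^2-|\rho_\kk+\chi|^2$. So only finitely many $K$-types have level at most $\ell$. By Proposition~\ref{prop:Ui}, $\Ui$ acts on all modules of level at most $\ell$ through one finite-dimensional quotient. Only finitely many $\imath$weights occur in these modules, since the action of the $K_\mu$ determines an $\imath$weight up to torsion. Thus $\Uidot/\Uidot[>\ell]$ is finite-dimensional and has a faithful semisimple module. Wedderburn's theorem gives the isomorphism in (2).

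By (F5), every basis element acts nontrivially on some simple module, so it has a well-defined level. By (1), the level is constant on two-sided cells. These cells are therefore finite.

For (3), apply (F6) to a vector in a direct sum of modules whose components span the $\zeta$-weight spaces of all simple modules of level $\ell$. We obtain $\la,\mu\gg0$ for which acting on $v_{\la,\mu}$ gives an injection
\[
\big(\Uidot[\ge\ell]/\Uidot[>\ell]\big)\mathbf 1_\zeta\longrightarrow\gr_\ell L^\imath(\la,\mu).
\]
By (F5) it sends basis elements to basis elements. Theorem~\ref{B}(2) now shows that every based left submodule of its source has a based complement. This says precisely that the left preorder is symmetric on the basis elements of level $\ell$.\qed

\end{document}
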